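\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amssymb,enumerate,hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\mass}{\mathfrak{m}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\dft}{\operatorname{def}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\exc}{\operatorname{exc}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
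\newtheorem{lemma}{Lemma}

\title{The sup-norm problem for arithmetic hyperbolic manifolds: a saving independent of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact congruence hyperbolic $n$-manifold defined by a quadratic form over a totally real field $F\neq\QQ$. We prove that $L^2$-normalized Hecke--Maa{\ss} forms on $X$ satisfy $\|\phi\|_\infty\ll_X\lambda_\phi^{(n-1)/4-\delta}$, where $\delta>0$ is an absolute constant. Theta lifts show that $\delta$ cannot exceed $1/4$, so the saving has the best possible order of magnitude in $n$.
\end{abstract}

\maketitle

\section{Introduction}

On a compact Riemannian manifold $X$ of dimension $n$, an $L^2$-normalized Laplace eigenfunction $\phi$ of eigenvalue $\lambda_\phi\geq 1$ obeys the local bound
\begin{equation}\label{eq:baseline}
\|\phi\|_\infty\ll_X\lambda_\phi^{\frac{n-1}{4}}.
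\end{equation}
Negative curvature improves this by a power of $\log\lambda_\phi$ \cite{Berard}. When $X$ is arithmetic and $\phi$ is also a Hecke eigenfunction, the sup-norm problem is to lower the exponent and to find out how far it can be lowered. It tests how strongly the quantum states of a chaotic system can concentrate, see \cite{RS,Sarnak}.

Strong savings are known in dimensions two and three \cite{IS,BHM}. For general groups, the savings obtained so far depend on the group. Blomer and Maga \cite{BM} treated $\mathrm{PGL}_n(\mathbb{Z})$, Maga and Z\'abr\'adi \cite{MZ} treated $\mathrm{PGL}_n(\mathbb{Z}[i])$, and Marshall \cite{Marshall} treated the quasi-split groups other than $\mathrm{SU}(n,n-1)$. Both \cite{MZ} and \cite{Marshall} identify the size of the maximal compact subgroup as the obstacle to going further. This obstacle is extreme for $\SO(n)\subset\SO(n,1)$, and hyperbolic manifolds of dimension $n\geq4$ lie outside all these results. Large subgroups cause the same difficulty in quantum unique ergodicity \cite{STS}.

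In this paper, we overcome the obstacle for $\SO(n,1)$ with no loss as the dimension grows. Let $F\neq\QQ$ be a totally real number field, and let $V$ be a quadratic space over $F$ of signature $(n,1)$ at one real place $v_0$ and positive definite at the others. We consider
\[
X:=G(F)\backslash\bigl(\HH\times G(\Af)/K\bigr),\qquad G:=\SO(V),
\]
where $\HH$ is hyperbolic $n$-space and $K\subset G(\Af)$ is any compact open subgroup. This is a finite union of compact congruence quotients of $\HH$. A Hecke--Maa{\ss} form on $X$ is a joint eigenfunction of the Laplacian and of the Hecke operators at the primes outside a fixed finite set.

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta>0$ such that for every $n\geq2$, every $X$ as above, and every $L^2$-normalized Hecke--Maa{\ss} form $\phi$ on $X$ with $\lambda_\phi\geq1$,
\[
\|\phi\|_\infty\ll_X\lambda_\phi^{\frac{n-1}{4}-\delta}.
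\]
\end{theorem}

For odd $n$, Brumley and Marshall \cite{BrM}, extending \cite{RS}, constructed forms with $\|\phi\|_\infty\gg\lambda_\phi^{(n-2)/4-\eps}$. Hence in every odd dimension, the largest admissible saving over \eqref{eq:baseline} lies between the two absolute constants $\delta$ and $1/4$.

The proof separates the points of $X$ into two classes. At points far from all large rational subspaces of small height, we use the amplifier of \cite{IS} and a count of Hecke returns. The remaining points are treated all at once, as if they formed a cusp: we show that mass there would force much more mass at smaller depth. This strategy is modelled on Soundararajan's proof of non-escape of mass \cite{Sound}, see also \cite{dFST}. Depth is measured through the canonical filtration of Stuhler and Grayson \cite{Stuhler,Grayson}, much as in \cite{EMM}, and our pigeonhole choice of scales goes back to \cite{BM,MZ}. The main new ingredients are the commutator identity of Lemma~\ref{lemma:local} and the weight \eqref{eq:weight}. Together they let us use primes of size $\lambda_\phi^{\eta}$, with $\eta$ tiny in terms of $n$, while $\eta$ does not enter the final exponent.

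The constant $\delta$ is effective but minuscule, and we do not determine the true exponent. The implied constant depends on $X$, hence on $n$. We make no claim about unitary groups or non-compact quotients.

\section{Reduction to a counting problem and a mass bound}

Put $N:=n+1$ and $\lambda_\phi=(n-1)^2/4+t^2$. We may assume that $t$ is large. Implied constants may depend on $X$ and on all fixed parameters.

Write $(\cdot,\cdot)$ for the bilinear form on $V$ and $\cO$ for the integers of $F$. Since $V$ is anisotropic, all its subspaces are non-degenerate. We realize $\HH$ as the set of $x\in V_{v_0}$ with $(x,x)=-1$, up to sign. Fix an integral lattice in $V$ whose completion is stable under $K$. Translating it by $g$ attaches an integral lattice $L_y\subset V$ to each point $y=(x,g)$. After shrinking $K$, we may assume that $G(F)$ acts freely.

Discarding finitely many primes, we only use odd primes $\fp$ at which the lattices $L_y$ are self-dual and $K$ is their full local stabilizer. Let $q$ be the norm of $\fp$. A \emph{$\fp$-neighbor} $y'$ of $y$ has the same $x$, and at $\fp$ its lattice is a self-dual lattice meeting $L_y$ in index $q$. Neighbors correspond to isotropic lines $\ell\subset L_y/\fp L_y$: the line is the image of $\fp L_{y'}$, and $L_y\cap L_{y'}$ is the preimage of $\ell^\perp$. There are $q^{N-2}(1+O(1/q))$ neighbors. The only Hecke operators we need are the self-adjoint operators
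\[
T_\fp f(y):=q^{-\frac{N-2}{2}}\sum_{y'}f(y'),\qquad T_\fp\phi=\lambda_\fp\phi.
\]

Let $\omega_t$ be the spherical function on $\HH$. Multiply it by a fixed non-negative, positive definite, smooth radial function of small support, and then by a constant $\asymp t^{n-1}$. By the mean value property, this yields a radial kernel $\Phi$ whose operator $\cK$ on $L^2(X)$ is positive and satisfies $\cK\phi=\phi$. We have $\Phi\ll t^{n-1}$, and by stationary phase
\begin{equation}\label{eq:kernel}
\Phi(\rho)=t^{n-1}(t\rho)^{-\frac{n-1}{2}}\sum_\pm e^{\pm it\rho}a_\pm(\rho),\qquad a_\pm^{(k)}(\rho)\ll_k\rho^{-k},\qquad\rho\geq1/t.
\end{equation}
The mean value property also gives
\begin{equation}\label{eq:meanvalue}
|\phi(y)|^2\ll t^n\int_{\dist(y,z)\leq1/t}|\phi(z)|^2\,dz.
\end{equation}

Next we introduce heights. For $y=(x,g)$ and $\tau\geq1$, put
\[
\|w\|_{v_0}^2:=(w,w)+(1+\tau^2)(w,x)^2,
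\]
and $\|w\|_v^2:=(w,w)$ at the other real places. These are Euclidean norms. For an $F$-subspace $U\subset V$, let $H_\tau(y,U)$ be the covolume of $L_y\cap U$ in these norms, normalized so that $\cO^k$ with its standard form has covolume $1$. Let $\Delta(y,U)$ be the index of $L_y\cap U$ in its dual lattice, and let $x_U$ be the orthogonal projection of $x$ to $U_{v_0}$. Given $\fp$, write $\overline U$ for the image of $L_y\cap U$ in $L_y/\fp L_y$.

\begin{lemma}\label{lemma:heights}
The heights have the following properties.
\begin{enumerate}[(a)]
\item $H_\tau(y,U+U')H_\tau(y,U\cap U')\leq H_\tau(y,U)H_\tau(y,U')$.
\item If $\tau\geq\tau'$, then $H_\tau(y,U)/H_{\tau'}(y,U)$ lies in $[1,\tau/\tau']$, increases with $U$, and is independent of $g$.
\item $H_\tau(y,U)^2=\Delta(y,U)\,|1+(1+\tau^2)(x_U,x_U)|\geq\Delta(y,U)\geq1$. If $H_\tau(y,U)<\tau$, then $U_{v_0}$ is positive definite and $(x_U,x_U)=\sinh^2\dist(x,Y_U)$, where $Y_U:=\HH\cap U_{v_0}^\perp$.
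\item Moving $x$ by $O(1/\tau)$ changes $H_\tau$ by a bounded factor.
\item Passing to the neighbor of a line $\ell$ multiplies $H_\tau(y,U)$ by $q^{-1}$, $1$ or $q$. The first case requires $\ell\subset\overline U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds in every Euclidean lattice \cite{Stuhler,Grayson}. The determinant formula for a rank one perturbation gives the identity in (c), and also $H_\tau^2=H_1^2(1+(\tau^2-1)s_U^2)$, where $s_U\leq1$ is the norm of $(\cdot,x)$ on $U_{v_0}$ for $\tau=1$. This proves (b). If $U_{v_0}$ is not positive definite, then $(x_U,x_U)\leq-1$, whence the rest of (c). In (d), the norms themselves change by a bounded factor. In (e), both $L_y\cap U$ and $L_{y'}\cap U$ contain their intersection with index $1$ or $q$, and $L_{y'}\cap U\not\subset L_y$ forces $\ell\subset\overline U$.
\end{proof}

The points close to a large subspace of small height form the sets
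\[
\cA(r,c):=\{y\in X:\ H_t(y,U)\leq t^c\text{ for some }U\text{ with }\codim U\leq r\}.
\]
Put $r_N:=N-3$ if $N<10^4$, and $r_N:=\lfloor7N/8\rfloor$ otherwise.

\begin{proposition}\label{prop:count}
Let $0<c<1$. If $y\notin\cA(r_N,c)$, then $|\phi(y)|^2\ll t^{n-1-c/101}$.
\end{proposition}

\begin{proposition}\label{prop:mass}
There is an absolute constant $0<c<1$ such that $\int_{\cA(r_N,c)}|\phi|^2\ll t^{-1-c}$.
\end{proposition}

These imply Theorem~\ref{thm:main}. Take $c$ from Proposition~\ref{prop:mass}. If $y\in\cA(r_N,c/2)$, then the ball in \eqref{eq:meanvalue} lies in $\cA(r_N,c)$ by Lemma~\ref{lemma:heights}(d), so $|\phi(y)|^2\ll t^{n-1-c}$. At all other points, Proposition~\ref{prop:count} applies with $c/2$.

Two remarks explain why the usual method does not suffice. If $x$ spans a fixed rational line, then about $q^{n-2}$ neighbors of $y$ fall on boundedly many points of $X$. For $n\geq4$ this exceeds the normalizing factor $q^{(n-1)/2}$, so the standard amplifier fails even with a perfect count. Moreover, a uniform saving calls for Hecke elements of height $t^c$. For large $n$, these include the reflections in vectors of size $t^{O(1/n)}$ almost orthogonal to $x$, and at a typical point such vectors span $V$. Hence $x$ cannot be exchanged for a common fixed point of the returns, as is done in \cite{BM,MZ}.

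\section{Counting away from rational subspaces}

We recall Minkowski's second theorem over $F$, see \cite{BV}. Let $M$ be an $\cO$-lattice of rank $k$ with Euclidean norms at the real places, and put $|w|:=\max_v\|w\|_v^{[F:\QQ]}$. Let $w_1,\dots,w_k\in M$ be $F$-independent vectors attaining the successive minima $\mu_1\leq\dots\leq\mu_k$ of $|\cdot|$. Then $\prod\mu_i$ is comparable to the covolume of $M$. Consequently, the $w_i$ span a sublattice of bounded index, and at each place they are orthogonal up to bounded distortion, with $\|w_i\|_v^{[F:\QQ]}\asymp\mu_i$. In particular,
\begin{equation}\label{eq:minkowski}
\#\{w\in M:|w|\ll\mu\}\ll\prod_i(1+\mu/\mu_i).
\end{equation}
Adding multiples of earlier vectors to later ones, we also see that
\begin{equation}\label{eq:bases}
\text{there are $\gg\prod_{a<i}\mu_i/\mu_a$ independent tuples $(w_i')$ in $M$ with $|w_i'|\ll\mu_i$.}
\end{equation}

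Now fix $y\notin\cA(r_N,c)$, and write $L:=L_y$ and $\tau:=t^{1-c/2}$. By Lemma~\ref{lemma:heights}(b),
\begin{equation}\label{eq:round}
H_\tau(y,U)>t^{c/2}\qquad\text{whenever }\dim U\geq N-r_N.
\end{equation}
For $\gamma\in\OO(V)(F)$, put $m(\gamma):=[L:L\cap\gamma^{-1}L]$ and $W_\gamma:=(\gamma-1)V$. We call $\gamma\neq1$ a \emph{return} if $\gamma x=x+O(t^{-1+c/4})$.

\begin{lemma}\label{lemma:returns}
Let $1\leq m\leq t^{c/4}$. Every return with $m(\gamma)\leq m$ satisfies $H_\tau(y,W_\gamma)\ll m^{1/2}$. If $N\geq10^4$, then the number of such returns is
\[
\ll_\eps t^\eps\bigl(m^{N/2}t^{-c/2}+m^{3N/8}\bigr).
\]
\end{lemma}

\begin{proof}
Write $W:=W_\gamma$, $M:=L\cap W$ and $\Delta:=\Delta(y,W)$. Then $\gamma$ is trivial on $W^\perp$ and $\gamma-1$ is invertible on $W$. Let $M'$ be the orthogonal projection of $L\cap\gamma^{-1}L$ to $W$. It has index $O(m)$ in the dual of $M$, and $(\gamma-1)M'\subset M$. Hence the norm of $\det((\gamma-1)|_W)$ is $\gg\Delta/m$.

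As $\gamma$ is bounded at every real place, it follows that $\Delta\ll m$ and that $(\gamma-1)|_W^{-1}$ is $O(m)$ at $v_0$. The identity $((\gamma-1)u,x)=(u,\gamma^{-1}x-x)$ now shows that $(\cdot,x)$ has norm $O(mt^{-1+c/4})=O(1/\tau)$ on $W_{v_0}$. Thus $\|w\|_{v_0}^2\asymp(w,w)$ on $W_{v_0}$, and $H:=H_\tau(y,W)\asymp\Delta^{1/2}\ll m^{1/2}$.

Let $N\geq10^4$. By \eqref{eq:round}, $k:=\dim W\leq N/8$. At the cost of $t^\eps$, fix $k$ and the dyadic sizes of the minima $\mu_i$ of $M$ and $\nu_i$ of $M'$.

We first count the $\gamma$ with a given $W$. Take independent $u_i\in M'$ with $|u_i|\ll\nu_i$, and put $w_i:=(\gamma-1)u_i\in M$. Then $|w_i|\ll\nu_i$, so $\nu_i\gg\mu_i\gg1$. Also $\Xi:=\prod\nu_i/\mu_i\ll m/H^2$. Since $\gamma$ is orthogonal,
\[
(u_a,w_b)+(w_a,u_b)=-(w_a,w_b).
\]
Hence $\gamma$ is determined by the $w_i$ and the elements $(u_a,w_b)\in\cO$ with $a<b$. The former can be chosen in $O(\Xi^k\prod_{a<i}\mu_i/\mu_a)$ ways by \eqref{eq:minkowski}, and the latter in $O(\prod_{a<b}\nu_a\nu_b)=O(\Xi^kH^{k-1})$ ways. By \eqref{eq:bases} for $M'$, each $\gamma$ arises $\gg\Xi^{-k}\prod_{a<i}\mu_i/\mu_a$ times. So each $W$ supports $O(H^{k-1}(m/H^2)^{3k})$ returns.

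Next we count the $W$. All minima of $L$ are $\gg1$. By \eqref{eq:round}, those of index at least $\lceil N/8\rceil$ are $\gg\Lambda:=t^{2c/N}$. So for $\mu\gg1$, the lattice $L$ has $O(\mu^N\min(\mu,\Lambda)^{-N/2})$ vectors with $|w|\ll\mu$. We choose $k$ such vectors and divide by the multiplicity \eqref{eq:bases}. As $H\asymp\prod\mu_i$, the number of returns is
\[
\ll H^N\Bigl(\frac{m}{H^2}\Bigr)^{3N/8}\prod_{i=1}^k\mu_i^{2(k-i)}\min(\mu_i,\Lambda)^{-N/2}.
\]
A factor with $\mu_i\leq\Lambda$ is $O(\mu_i^{-N/4})$. If all factors are of this kind, the bound is $O(m^{3N/8})$. Otherwise exactly the last $l\geq1$ minima exceed $\Lambda$. The product is then $\ll(H^2t^{-c})^l\ll t^{-c/2}$, and the factor in front of it is $O(m^{N/2})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
Let $P:=t^{c/100}$, and let $\cP$ be the set of primes of norm in $[P,2P]$. Let $\kappa_\fp=1+O(1/q)$ be the coefficient of the identity in $T_\fp^2$. One of $\pm T_\fp$ and $\kappa_\fp-T_\fp^2$ has eigenvalue at least $1/2$ on $\phi$. Let $\cT$ be the sum over $\cP$ of the operators so chosen. Positivity of $\cT\cK\cT$ gives
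\[
(\#\cP)^2|\phi(y)|^2\ll\sum_{\gamma\in G(F)}|a(\gamma)|\,|\Phi(\dist(x,\gamma x))|,
\]
where $a(\gamma)$ is the coefficient of $\cT^2$ at $g^{-1}\gamma g$. Since $\Phi$ has small support, each lattice $\gamma L$ occurs at most once. It suffices to show that the sum is $O(t^{n-1}P)$.

The term $\gamma=1$ is admissible. In all other terms, $P\leq m(\gamma)\leq(2P)^4$. The coefficients have total size $O(P^{2N})$, so by \eqref{eq:kernel}, the terms with $\dist(x,\gamma x)>t^{-1+c/4}$ contribute
\[
\ll t^{n-1}P^{2N}t^{-c(n-1)/8}\leq t^{n-1}.
\]
In the remaining terms, one of $\pm\gamma$ is a return.

We use two standard local facts \cite{Macdonald}. The operator $T_\fp$ has norm $O(1)$ on $\ell^2$ of the set of self-dual lattices at $\fp$. The number of such lattices in relative position $a_1\geq a_2\geq\dots\geq0$ to a given one is $\gg q^{\sum a_i(N-2i)}$. Hence $a(\gamma)\ll\prod_\fp q^{-\sum a_i(N-2i)/2}$, where at most two primes occur and $\sum a_i\leq4$.

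If $N\geq10^4$, this gives $a(\gamma)\ll P^{20}m(\gamma)^{-N/2}$. By Lemma~\ref{lemma:returns}, the returns contribute
\[
\ll t^{n-1+\eps}P^{20}(t^{-c/2}+P^{-N/8})\ll t^{n-1}.
\]

If $N<10^4$, the sum of any three spaces $W_\gamma$ has height $H_\tau\ll t^{3c/8}$, so it has dimension at most $2$ by \eqref{eq:round}. All the $W_\gamma$ therefore lie in one space $U$ with $\dim U\leq2$ and $\Delta(y,U)\leq t$. We omit from $\cP$, from the outset, the $O(1)$ primes at which $L\cap U$ is not self-dual. At any other prime, a space of dimension at most $2$ has $O(1)$ self-dual lattices within a bounded distance of a given one. So each pair of primes gives $O(1)$ returns. Their coefficients are $O(1/P)$ if the primes differ and $O(1)$ otherwise, and the total is $O(t^{n-1}P)$.
\end{proof}

\section{Canonical subspaces}

The rest of the paper proves Proposition~\ref{prop:mass}. We compare heights at two precisions. Fix $B\geq1$ and $c_1>0$ with $2Bc_1<1$, let $0<\sigma\ll\log t$, and put $t':=t^{1-2Bc_1}$. Define
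\[
d_0(y,U):=\sigma\dim U-\log H_t(y,U),\qquad d_1(y,U):=\sigma\dim U-\log H_{t'}(y,U),
\]
and $D_i(y):=\max_Ud_i(y,U)$. Then $0\leq D_0\leq D_1\leq N\sigma$. We think of $D_0$ as the depth of $y$, and we often drop $y$ from the notation. By Lemma~\ref{lemma:heights}(a)--(b),
\begin{equation}\label{eq:supermodular}
d_{i'}(U+U')-d_{i'}(U)\geq d_i(U')-d_i(U\cap U'),\qquad0\leq i\leq i'\leq1.
\end{equation}
The \emph{defect}, the \emph{gap} and the \emph{excess} of a pair $(y,U)$ are
\[
\dft:=D_0-d_0(U),\qquad\gap:=\min_{U'\supsetneq U}\bigl(d_0(U)-d_0(U')\bigr),\qquad\exc:=\max_{U'\supset U}d_1(U')-d_0(U).
\]
Finally, let $E(y)$ be the largest subspace maximizing $d_1(U)+\sigma\dim U$.

\begin{lemma}\label{lemma:canonical}
At every point $y$, the following hold.
\begin{enumerate}[(a)]
\item Every $U$ satisfies $D_1-D_0\leq\exc\leq D_1-D_0+\dft$.
\item For any real $s$, at most one $U$ satisfies $\dft\leq s<\gap$.
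\item If $d_i(U)>D_i-\sigma$ for $i=0$ or $i=1$, then $U\subset E(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The upper bound in (a) is clear. If $U_1$ maximizes $d_1$, then \eqref{eq:supermodular} gives $d_1(U_1+U)-d_0(U)\geq D_1-D_0$, which is the lower bound. If $U,U'$ are both as in (b), then $d_0(U+U')\geq d_0(U)-s$. So $U'\subset U$, and symmetrically $U\subset U'$. In (c), \eqref{eq:supermodular} gives $d_1(E+U)-d_1(E)>-\sigma$, which forces $E+U=E$.
\end{proof}

\begin{lemma}\label{lemma:schmidt}
For any $y$, $\tau\geq1$, $\sigma\geq0$ and $R\geq1$, the function $\sigma\dim U-\log H_\tau(y,U)$ is within $\log R$ of its maximum $D$ for only $O(R^N)$ subspaces $U$.
\end{lemma}

\begin{proof}
Let $w_1,\dots,w_N$ attain the minima $\mu_i$ of $L_y$, and let $h(U)$ be the usual height of the Pl\"ucker point of $U$ in this basis. If $\dim U=j$, then near-orthogonality gives
\[
H_\tau(y,U)\gg h(U)\min_{\#I=j}\prod_{i\in I}\mu_i\gg h(U)e^{\sigma j-D}.
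\]
So our subspaces have $h(U)\ll R$. By Schmidt \cite{Schmidt}, $F^N$ has $O(R^N)$ subspaces of height $O(R)$.
\end{proof}

The next bound uses no Hecke operators. It shows that $D_1-D_0$ controls the clustering of the submanifolds $Y_U$.

\begin{lemma}\label{lemma:apriori}
Let $\Omega\subset X$ be measurable. Assume that at each $y\in\Omega$, some maximizer $U$ of $d_0$ has $H_t(y,U)\leq t^{2c_1}$ and has dimension $j$ with $B(j-2)\geq2(N+j)$. Then
\[
\int_\Omega e^{-B(D_1-D_0)}|\phi|^2\ll t^{-1}(\log t)^2.
\]
\end{lemma}

\begin{proof}
Splitting $\Omega$ into $O((\log t)^2)$ parts, we may assume that $j$, $\lfloor D_0\rfloor$ and $\lfloor D_1\rfloor$ are constant, and that $\Omega$ lies in a small ball. We lift this ball to the center of the Klein model, where the $Y_U$ are affine subspaces. After a further bounded splitting, their directions are within a small angle of each other. Put $R:=\min(e^{\lfloor D_1\rfloor-\lfloor D_0\rfloor},t^{2c_1})$. As $\cK$ is positive and fixes $\phi$, we have $\int_\Omega|\phi|^2\leq\|1_\Omega\cK1_\Omega\|$. It suffices to bound this norm by $O(R^B/t)$.

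Partition $\Omega$ into sets $\Omega_U$ according to the maximizer. By Lemma~\ref{lemma:heights}(c), on $\Omega_U$ we have $t\dist(x,Y_U)\leq t^{2c_1}\leq t/t'$, and then also $t\dist(x,Y_U)\ll H_t/H_{t'}\leq e^{D_1-D_0}$. So $\Omega_U$ is within $O(R/t)$ of $Y_U$. By Lemma~\ref{lemma:heights}(d) and Lemma~\ref{lemma:schmidt} (with $\tau=1$ and $\sigma=0$), there are $O(t^{2c_1N})$ sets $\Omega_U$. The same lemmata with $\tau=t'$ show that only $O(R^N)$ of them meet a ball of radius $O(1/t')$.

Decompose $\cK$ smoothly into operators $\cK_\rho$ supported at dyadic distances $\asymp\rho\geq1/t$, plus one supported at distance $O(1/t)$, whose norm is trivially $O(1/t)$. We claim that
\begin{equation}\label{eq:flats}
\|\cK_\rho\|\ll\rho,\qquad\|1_{\Omega_U}\cK_\rho1_{\Omega_{U'}}\|\ll t^{-1}R^j(t\rho)^{1-j/2}.
\end{equation}
To see this, foliate the two neighborhoods by translates of $Y_U$ and $Y_{U'}$, and put $m:=n-j$. Cut a pair of leaves into patches whose diameter is a small multiple of $\rho$, so that each patch interacts with $O(1)$ others. After rescaling by $\rho$, the distance function on a pair of patches has bounded derivatives and is $C^2$-close to the Euclidean one. Its mixed Hessian is therefore close to a multiple of the orthogonal projection along the connecting direction.

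The leaves are almost parallel, so this Hessian has a minor of order $m-1$ of size $\gg1$. Freezing one variable on each leaf, we apply H\"ormander's $L^2$ estimate for non-degenerate phases \cite{Hormander}. It bounds the operator with kernel $e^{\pm it\dist}a_\pm$ by $O(\rho^m(t\rho)^{-(m-1)/2})$, and this bound is trivial if $m=0$. Multiplying by the amplitude in \eqref{eq:kernel} and by the transversal volume $(R/t)^j$ gives the second claim. The first is the same computation with $j=0$.

By \eqref{eq:flats}, the scales $\rho\leq R^B/t$ contribute $O(R^B/t)$. The scales $R^B/t<\rho\leq1/t'$ contribute
\[
\ll t^{-1}R^{N+j}R^{B(1-j/2)}\leq t^{-1}.
\]
The scales $\rho>1/t'$ obey the same bound with $t^{2c_1}$ in place of $R$.
\end{proof}

\section{Moving lattices}

Fix $3\leq j\leq N-1$ and put $r:=N-j$. Let $\cY$ be the space of pairs $(y,U)$ with $\dim U=j$, modulo $G(F)$. It is a countable covering of $X$, and we lift the measure and $\phi$ to it. Passing to a neighbor keeps $U$ fixed, so $T:=T_\fp$ is a self-adjoint operator on $L^2(\cY)$, and $T\phi=\lambda_\fp\phi$ pointwise.

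Write $Z:=U^\perp$. A point of $\cY$ is \emph{split} if $L_y\cap U$ is self-dual at $\fp$. Then $L_y=(L_y\cap U)\oplus(L_y\cap Z)$ at $\fp$, and the neighbor of a line $\ell$ is split exactly when $\ell\subset\overline U$ or $\ell\subset\overline Z$. We call these moves \emph{$U$-steps} and \emph{$Z$-steps}. For $f$ supported on split points, we accordingly write
\[
Tf=Af+Jf,\qquad A=A_U+A_Z,
\]
where $Jf$ is supported on non-split points. The norm of $A$ can be a large power of $q$, but the large terms cancel in the following identity. The identity is related to the formula of Murase and Sugano \cite{MS}, in which a sum over such lattices gives a quotient of two $L$-factors.

\begin{lemma}\label{lemma:local}
On functions supported on split points,
\[
TJ-JA=\kappa+(q-1)A_UA_Z+R_1+R_2.
\]
Here $\kappa$ is multiplication by a function of size $1+O(1/q)$, the operators $R_1,R_2$ move two steps to non-split points, and
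\[
\|J\|,\|R_1\|\ll1,\qquad\|R_2\|\ll q^{(1-r)/2}+q^{(1-j)/2}+q^{2-N/2}.
\]
Suppose that a subspace $E(y)$ of codimension at least $r_0$ is given at each point $y$ of a set of split points. Call $(y,z)$ \emph{exceptional} if $L_z\cap E(y)\not\subset L_y$. Then the kernels of $J$ and $R_1$, restricted to exceptional pairs, define operators of norm $O(q^{2-r_0/2})$.
\end{lemma}

\begin{proof}
All lattices are localized at $\fp$. Two steps lead from $y$ either back to $y$, or to a point $z$ of one of two kinds. If $L_y/(L_y\cap L_z)\cong\cO/\fp^2$, we call $z$ \emph{cyclic}, and $y,z$ have one common neighbor. Otherwise we call $z$ \emph{planar}. Then the image $\Pi$ of $\fp L_z$ in $L_y/\fp L_y$ is a totally isotropic plane, whose $q+1$ lines give the common neighbors. There are $O(q^{2N-7})$ such planes, each coming from $q$ points $z$. At a common neighbor, the lines leading to $y$ and $z$ are orthogonal exactly in the planar case.

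Let $y$ be split. The kernel of $q^{N-2}TJ$ at $(y,z)$ is the number of non-split common neighbors. The kernel of $q^{N-2}JA$ is the number of split common neighbors if $z$ is non-split, and zero otherwise.

The point $z=y$ gives $\kappa$. If $z\neq y$ is split and there is a non-split common neighbor, then both components of the lattice change by one step. In this case $\Pi$ has $q-1$ non-split lines, and we obtain $(q-1)A_UA_Z$. The non-split $z$ with no split common neighbor define $R_1$, and the other non-split $z$ define $R_2$.

We bound $J$ and $R_1$ by Schur's test, so we count the $y$ belonging to a given $z$. Put $M:=L_z\cap U$. In $J$ and in the cyclic part of $R_1$, the first line lies in neither $\overline U$ nor $\overline Z$. Hence $M\subset L_y\cap U$, with a cyclic quotient of length at most $2$. So $M$ is the orthogonal sum of a self-dual lattice and a lattice of rank at most $2$, and it has $O(1)$ self-dual overlattices. The same holds in $Z$, so there are $O(1)$ points $y$.

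In the planar part of $R_1$, the plane $\Pi$ projects isomorphically to planes $\Pi_U\subset\overline U$ and $\Pi_Z\subset\overline Z$ carrying opposite forms, and $M$ is the preimage of $\Pi_U^\perp$. Let $M^\vee$ be the dual of $M$. Then $L_y\cap U$ gives a maximal isotropic subspace of
\[
(M^\vee\cap\fp^{-1}M)/(M+\fp M^\vee),
\]
a non-degenerate quadratic space whose dimension is twice that of the radical of $\Pi_U$. So there are $O(1)$ points $y$, unless $\Pi_U$ and $\Pi_Z$ are totally isotropic. In that case there are $O(q^2)$, but a given $y$ has only $O(q^{2j-3}q^{2r-3}q^{-4})=O(q^{2N-10})$ such planes. Schur's test gives $\|J\|,\|R_1\|\ll1$.

For an exceptional pair, the first line, respectively the plane, meets $\overline{E(y)}$ non-trivially. There are $O(q^{N-1-r_0})$ such lines and $O(q^{2N-5-r_0})$ such planes. Schur's test now gives $O(q^{2-r_0/2})$.

It remains to treat $R_2$. If $\Pi$ lies in $\overline U$ or $\overline Z$, then $z$ is split, so our pairs have one or two split common neighbors. Apart from an error $O(q^{3-N})$ in the kernel at pairs with two,
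\begin{equation}\label{eq:radon}
R_2f(z)=q^{2-N}\sum_{y'}\sum_\ell f(y'_\ell)\,(q1_{\ell\perp\ell'}-1).
\end{equation}
Here $y'$ runs over the $O(1)$ split neighbors of $z$, the line $\ell'$ leads from $y'$ to $z$, and $\ell$ runs over the lines giving split neighbors $y'_\ell$ of $y'$. A given $y$ lies in $O(q^{N-3})$ of the error pairs and a given $z$ in $O(q)$, so the error has norm $O(q^{2-N/2})$.

Fix $y'$ and consider the lines $\ell\subset\overline U$. For $u\in\overline U$, the function $q1_{\ell\perp u}-1$ is the sum of the additive characters of $\overline U$ indexed by $\ell\setminus\{0\}$. Each $u$ is the $\overline U$-component of at most $2q^{r-1}$ isotropic vectors, and each line $\ell'$ has $q-1$ generators. By Parseval,
\[
\sum_{\ell'}\Bigl|\sum_{\ell\subset\overline U}f(y'_\ell)(q1_{\ell\perp\ell'}-1)\Bigr|^2\leq2q^{N-1}\sum_{\ell\subset\overline U}|f(y'_\ell)|^2.
\]
Integrating over $y'$, we see that this part of \eqref{eq:radon} has squared norm $\ll q^{4-2N}q^{N-1}q^{j-2}=q^{1-r}$. The lines in $\overline Z$ give $q^{1-j}$ in the same way.
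\end{proof}

\section{The endgame}

Let $\mathrm{M}(r,c)$ denote the assertion that $\int_{\cA(r,c)}|\phi|^2\ll t^{-1-c}$. As $H_t(y,V)\geq t$, the assertion $\mathrm{M}(0,1/2)$ is trivial. Put $\eps_0:=10^{-12}$.

\begin{lemma}\label{lemma:step}
Let $0<c\leq1/2$, and assume one of the following:
\begin{enumerate}[(a)]
\item $1\leq r_0=r_1\leq\min(N-3,10^4)$;
\item $N\geq10^4$ and $200\leq r_0\leq r_1\leq\min(r_0+\eps_0N,7N/8)$.
\end{enumerate}
Then $\mathrm{M}(r_0-1,c)$ implies $\mathrm{M}(r_1,10^{-18}c)$.
\end{lemma}

\begin{proof}
\emph{Step 1: the weight.} Take $(B,\nu):=(10^5,r_1)$ in case (a) and $(B,\nu):=(21,N)$ in case (b). Put
\[
\cL:=\log t,\quad\theta:=10^{-5},\quad c_1:=10^{-6}c,\quad c':=\eps_0c_1,\quad\sigma:=c_1\cL/\nu,\quad d:=(N-r_1)\sigma-\theta c_1\cL.
\]
If $d_0(y,U)\geq d$, then
\begin{equation}\label{eq:range}
\codim U\leq r_1+\theta\nu,\qquad H_t(y,U)\leq t^{2c_1}.
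\end{equation}
So $\codim U\leq r_1$ in case (a), and $\dim U\geq N/9$ in case (b). In both cases, Lemma~\ref{lemma:apriori} applies to $\{D_0\geq d\}$.

Let $\cB:=\cA(r_0-1,c/2)$. If $D_0(y)\geq d$, then comparing $E(y)$ with a maximizer $U$ of $d_0$ gives
\[
\log H_{t'}(y,E(y))\leq\log H_t(y,U)+2\sigma\codim U\leq6c_1\cL.
\]
Thus $H_t(y,E(y))\leq t^{(6+2B)c_1}\leq t^{c/2}$, and
\begin{equation}\label{eq:envelope}
\codim E(y)\geq r_0\qquad\text{if }D_0(y)\geq d\text{ and }y\notin\cB.
\end{equation}
Define
\begin{equation}\label{eq:weight}
\Psi:=\exp\Bigl(\frac{D_0-d}{4}-B(D_1-D_0)\Bigr),\qquad I:=\int_{D_0\geq d}\Psi|\phi|^2.
\end{equation}
We shall prove that $I\leq t^{-1+c'}$ for large $t$.

This suffices. On $\cA(r_1,c')\setminus\cB$, we have $D_0\geq(N-r_1)\sigma-c'\cL$. We also have $D_1\leq(N-r_0)\sigma$ there, by Lemma~\ref{lemma:canonical}(c) and \eqref{eq:envelope}. So $D_1-D_0\leq2c'\cL$, and
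\[
\Psi\geq t^{(\theta c_1-c')/4-2Bc'}\geq t^{2c'}.
\]
The mass of $\cB$ is $O(t^{-1-c})$ by assumption, so $\mathrm{M}(r_1,c')$ follows.

\emph{Step 2: an extremal set.} Suppose that $I>t^{-1+c'}$. Since $\Psi\leq t^{c_1}$, our assumption gives
\begin{equation}\label{eq:tiny}
\int_{\cA(r_0-1,c)}\Psi|\phi|^2\ll t^{-c'}I.
\end{equation}
By Lemma~\ref{lemma:apriori}, the range $d\leq D_0\leq d+c'\cL$ also contributes $o(I)$. So at least half of $I$ comes from points $y\notin\cB$ with $D_0>d+c'\cL$.

Fix constants $0<\alpha_0<\dots<\alpha_{N+1}$ such that $\alpha_{N+1}$ and all ratios $\alpha_k/\alpha_{k+1}$ are sufficiently small in terms of $N$ and $c$. At a given $y$, the largest dimension of a subspace with $\dft\leq\alpha_k\cL$ is non-decreasing in $k$, so it takes the same value at two consecutive indices. Hence for some $k\leq N$, there is a $U$ with $\dft\leq\alpha_k\cL$ and $\gap\geq\alpha_{k+1}\cL/2$.

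By the pigeonhole principle, a part $\gg I/\cL^2$ of the integral comes from points sharing the values of
\[
k,\qquad j:=\dim U,\qquad a:=\lfloor d_0(U)\rfloor,\qquad b:=\lceil\exc\rceil.
\]
Note that $a\geq d+c'\cL/2$. Put
\[
\alpha:=\alpha_k,\qquad\beta:=\alpha_{k+1}/10,\qquad P:=t^{\sqrt{\alpha\beta}},\qquad Q:=Ie^{Bb-(a-d)/4}.
\]
Thus $t^\alpha$ is a very small power of $P$, and $P$ is a very small power of $t^\beta$. We may also assume that $10\beta\cL<\sigma$ and $10\beta<c'$. Let $\cP$ be the set of primes of norm in $[P,2P]$, write $\mass(\cdot)$ for the integral of $|\phi|^2$ over a subset of $\cY$, and define
\[
S:=\{(y,U)\in\cY:\ y\notin\cB,\ \lfloor d_0(U)\rfloor=a,\ \exc\leq b,\ \dft\leq\beta\cL,\ \gap\geq5\beta\cL\}.
\]
This set contains the pairs selected above. At those, $\Psi\ll t^{(B+1)\alpha}I/Q$ by Lemma~\ref{lemma:canonical}(a). Therefore
\begin{equation}\label{eq:lower}
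\mass(S)\gg P^{-1/4}Q.
\end{equation}

Let $S^+$ consist of the points within two $\fp$-steps of $S$ for some $\fp\in\cP$. One step changes each $d_i(U')$ by at most $\log q$. So on $S^+$ we have $D_0\geq d$, $\dft\leq2\beta\cL<\gap$ and $\exc\leq b+4\log2P$. By Lemma~\ref{lemma:canonical}(b), $S^+$ maps injectively to $X$. By Lemma~\ref{lemma:canonical}(a),
\[
\Psi\gg P^{-1/2}\exp\bigl(\dft/4-B(\exc-b)\bigr)I/Q\qquad\text{on }S^+.
\]
Let $S^{\mathrm{deep}}$ be the part of $S^+$ where $\dft>\beta\cL/2$ or $y\in\cA(r_0-1,c)$. The definition of $I$ and \eqref{eq:tiny} now give
\begin{equation}\label{eq:upper}
\mass(S^+\cap\{\exc\leq b\})\ll P^{1/2}Q,\qquad\mass(S^+)\ll P^{4B+1}Q,\qquad\mass(S^{\mathrm{deep}})\ll P^{4B+1}t^{-\beta/8}Q.
\end{equation}

Call a quantity \emph{negligible} if it is $O(Q/P)$. Consider a pairing $\langle Cf_1,f_2\rangle$ with $\|f_1\|^2,\|f_2\|^2\ll\mass(S^+)$. By \eqref{eq:upper}, it is negligible in each of two situations:
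\begin{enumerate}[(i)]
\item $\|C\|\ll P^{2N}$, and $\|f_i\|^2\ll\mass(S^{\mathrm{deep}})$ for one $i$;
\item we are in case (b), and $\|C\|\ll P^{-90}$.
\end{enumerate}

\emph{Step 3: the ways of leaving $S$.} Fix $\fp\in\cP$, let $S_\fp$ be the split part of $S$, and let $(y,U)\in S_\fp$. By Lemma~\ref{lemma:canonical}(c), $U\subset E:=E(y)$. In case (a), \eqref{eq:range} and \eqref{eq:envelope} force $E=U$. In case (b), they give $\dim E-j\leq r-r_0\leq(\eps_0+\theta)N$, where $r=N-j$.

A $U$-step preserves the heights of all $U'\supset U$, hence also $d_0(U)$, $\exc$ and $\gap$. A $Z$-step preserves $d_0(U)$. Call a $Z$-step from $S_\fp$ \emph{bad} if it destroys the condition on $\exc$ or on $\gap$. A split neighbor outside $S$ that is not reached by a bad step has $\dft>\beta\cL$ or lies over $\cB$. So it lies in $S^{\mathrm{deep}}$, together with all its neighbors.

In a bad step, some $d_i(U')$ with $U'\supsetneq U$ increases past the threshold in the definition of $S$. Using Lemma~\ref{lemma:canonical}(a) when $i=1$, we see that $d_i(y,U')\geq D_i(y)-7\beta\cL$. So $U'\subset E$, and by Lemma~\ref{lemma:heights}(e), the line of the step lies in $\overline E\cap\overline Z$. Thus there are no bad steps in case (a). In case (b), at most $q^{r-r_0}$ of them start at any point, and at most $q^r$ end at any point. The corresponding part $A^\flat$ of $A_Z$ satisfies
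\begin{equation}\label{eq:light}
\|A^\flat\|\ll q^{1+(r-r_0-j)/2}\ll P^{-90},\qquad q\|A_U\|\|A^\flat\|\ll q^{1-r_0/2}\ll P^{-90}.
\end{equation}

Next suppose that a point $z$ within two steps of $y$ has $\exc>b$, and let $U'\supset U$ attain its excess. As before, $U'\subset E$. Moreover, $U'\neq U$ by Lemma~\ref{lemma:heights}(b), so this cannot happen in case (a). In case (b), the pair $(y,z)$ must be exceptional. Otherwise $L_z\cap U'\subset L_y$, and
\[
\frac{H_{t'}(z,U')}{H_{t'}(y,U')}=[L_y\cap U':L_z\cap U']\geq[L_y\cap U:L_z\cap U]=\frac{H_t(z,U)}{H_t(y,U)},
\]
so the excess at $z$ would be at most that at $y$. By Lemma~\ref{lemma:local}, the parts of $J$, $R_1$ and $R_2$ that lead from $S_\fp$ to $\{\exc>b\}$ therefore vanish in case (a) and have norm $O(P^{-90})$ in case (b). (In case (b), the whole of $R_2$ is this small.)

\emph{Step 4: growth of mass.} Let $m_\fp$ be the mass of the points of $S^+\cap\{\exc\leq b\}$ that are non-split at $\fp$. We claim that
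\begin{equation}\label{eq:growth}
\mass(S_\fp)\ll m_\fp+Q/P.
\end{equation}
Let $\chi$ be the indicator of $S_\fp$, and put $f:=\chi\phi$. On split points, the eigenvalue equation reads $\psi:=J^*\phi=(\lambda_\fp-A)\phi$. Hence $(\lambda_\fp-A)f=\chi\psi+(\chi A-A\chi)\phi$. We apply Lemma~\ref{lemma:local} to $f$ and pair with $\phi$, obtaining
\[
\langle\kappa f,\phi\rangle=\|\chi\psi\|^2+\langle(\chi A-A\chi)\phi,\psi\rangle-(q-1)\langle A_UA_Zf,\phi\rangle-\langle(R_1+R_2)f,\phi\rangle.
\]
The left-hand side is $\asymp\|f\|^2=\mass(S_\fp)$. By Step 3 and $\|J\|,\|R_1\|,\|R_2\|\ll1$, the first term on the right is $O(m_\fp)$ and the last is $O(\|f\|m_\fp^{1/2})$, up to negligible errors.

The second term only involves steps between $S_\fp$ and split points outside it, with $\phi$ evaluated at one end and $\psi$ at the other. The bad steps are negligible by (ii) and \eqref{eq:light}. On the set of outer ends of the other steps, both $\phi$ and $\psi$ have squared norm $O(\mass(S^{\mathrm{deep}}))$, so (i) applies.

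The operator in the third term has norm $\ll q\cdot q^{j-2}q^{r-2}q^{2-N}=1/q$. So the paths ending in $S_\fp$ contribute $O(\|f\|^2/q)$. Every other path starts with a bad step or ends in $S^{\mathrm{deep}}$, and these are negligible for the same two reasons. This proves \eqref{eq:growth}.

On $S^+$ we have $\Delta(y,U)\leq t$ by \eqref{eq:range}, so each point is non-split at only $O(1)$ primes of $\cP$. Summing \eqref{eq:growth} over $\cP$ and using the first bound in \eqref{eq:upper}, we find that
\[
\#\cP\cdot\mass(S)\ll P^{1/2}Q.
\]
Since $\#\cP\gg P/\log P$, this contradicts \eqref{eq:lower} for large $t$.
\end{proof}

If $N<10^4$, then $N-3$ applications of Lemma~\ref{lemma:step}(a) lead from $\mathrm{M}(0,1/2)$ to codimension $r_N$. If $N\geq10^4$, we apply part (a) $199$ times and then part (b) at most $10^{12}$ times. In both cases the number of steps is bounded absolutely, and each step multiplies $c$ by $10^{-18}$. This establishes Proposition~\ref{prop:mass}, and Theorem~\ref{thm:main} follows.

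\begin{thebibliography}{EMM98}

\bibitem[B\'er77]{Berard} P.~B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. 155 (1977).

\bibitem[BHM16]{BHM} V.~Blomer, G.~Harcos, D.~Mili\'cevi\'c, \emph{Bounds for eigenforms on arithmetic hyperbolic 3-manifolds}, Duke Math. J. 165 (2016).

\bibitem[BM16]{BM} V.~Blomer, P.~Maga, \emph{Subconvexity for sup-norms of cusp forms on $\mathrm{PGL}(n)$}, Selecta Math. 22 (2016).

\bibitem[BV83]{BV} E.~Bombieri, J.~Vaaler, \emph{On Siegel's lemma}, Invent. Math. 73 (1983).

\bibitem[BrM23]{BrM} F.~Brumley, S.~Marshall, \emph{Concentration properties of theta lifts on orthogonal groups}, arXiv:2309.06433.

\bibitem[dFS24]{dFST} A.~de Faveri, Z.~Shem-Tov, \emph{Non-escape of mass for arithmetic quantum limits on hyperbolic 4-manifolds}, arXiv:2405.04221.

\bibitem[EMM98]{EMM} A.~Eskin, G.~Margulis, S.~Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).

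\bibitem[Gra84]{Grayson} D.~Grayson, \emph{Reduction theory using semistability}, Comment. Math. Helv. 59 (1984).

\bibitem[H\"or73]{Hormander} L.~H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. 11 (1973).

\bibitem[IS95]{IS} H.~Iwaniec, P.~Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).

\bibitem[Mac71]{Macdonald} I.~G.~Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras, 1971.

\bibitem[MZ23]{MZ} P.~Maga, G.~Z\'abr\'adi, \emph{The sup-norm problem for automorphic cusp forms of $\mathrm{PGL}(n,\mathbb{Z}[i])$}, arXiv preprint, January 2023.

\bibitem[Mar14]{Marshall} S.~Marshall, \emph{Upper bounds for Maass forms on semisimple groups}, arXiv:1405.7033.

\bibitem[MS94]{MS} A.~Murase, T.~Sugano, \emph{Shintani function and its application to automorphic $L$-functions for classical groups I}, Math. Ann. 299 (1994).

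\bibitem[RS94]{RS} Z.~Rudnick, P.~Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. 161 (1994).

\bibitem[Sar04]{Sarnak} P.~Sarnak, \emph{Letter to Morawetz}, 2004.

\bibitem[Sch67]{Schmidt} W.~M.~Schmidt, \emph{On heights of algebraic subspaces and diophantine approximations}, Ann. of Math. 85 (1967).

\bibitem[SS24]{STS} Z.~Shem-Tov, L.~Silberman, \emph{Homogeneity of arithmetic quantum limits for hyperbolic 4-manifolds}, arXiv:2402.18218.

\bibitem[Sou10]{Sound} K.~Soundararajan, \emph{Quantum unique ergodicity for $\mathrm{SL}_2(\mathbb{Z})\backslash\mathbb{H}$}, Ann. of Math. 172 (2010).

\bibitem[Stu76]{Stuhler} U.~Stuhler, \emph{Eine Bemerkung zur Reduktionstheorie quadratischer Formen}, Arch. Math. 27 (1976).

\end{thebibliography}

\end{document}
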